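\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=black}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title[The pluriclosed flow on torus bundles]{Convergence of the pluriclosed flow on torus bundles over Calabi--Yau manifolds}
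\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limit of the pluriclosed flow, for arbitrary initial data, on holomorphic principal torus bundles over projective Calabi--Yau manifolds whose characteristic classes are of type $(1,1)$ and span a big class. The forms $\omega_t/\sqrt t$ converge to the singular Ricci-flat K\"ahler metric of a birational model of the base, plus an effective divisor. The model is selected by maximizing the volume of divisors over an ellipsoid, and the divisor is the negative part of a Zariski decomposition. In particular, on some simply connected non-K\"ahler Calabi--Yau threefolds the flow contracts a curve of the base at infinite time. Over a minimal model of general type, $\omega_t/t$ converges to the K\"ahler--Einstein metric of the canonical model.
\end{abstract}

\maketitle

\section{Introduction}
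A Hermitian metric $g$ with fundamental form $\omega=\ii g_{i\bar j}\,dz^i\wedge d\bar z^j$ is \emph{pluriclosed} if $\ddb\omega=0$. The \emph{pluriclosed flow} of Streets and Tian \cite{ST10} is
$$
\frac{\partial}{\partial t}\omega_t=-\rho_B^{1,1}\,,
$$
where $\rho_B$ is the Bismut--Ricci form. It extends the K\"ahler--Ricci flow, and its purpose is to find canonical geometric structures on non-K\"ahler manifolds \cite{ST13,Str20}. One therefore wants to know both that solutions exist for a long time and what they converge to. Limits have been identified, for instance, in the following cases:
\begin{itemize}
\item K\"ahler manifolds with $c_1=0$ or $c_1<0$ \cite{Str26};

\vspace{0.1cm}
\item Bismut-flat manifolds, in the torsion class of a flat metric \cite{GFJS23};

\vspace{0.1cm}
\item locally homogeneous metrics on surfaces \cite{Bol16}, and left-invariant metrics on $2$-step nilpotent and almost-abelian groups \cite{AL19};

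\vspace{0.1cm}
\item invariant metrics on torus bundles over Riemann surfaces \cite{Str22}.
\end{itemize}
Fusi, Stanfield and Vezzoni \cite{FSV26} proved long-time existence for all initial data on nilmanifolds and on certain torus bundles over nonpositively curved K\"ahler manifolds, and they asked about holomorphic principal torus bundles over K\"ahler manifolds in general. In this paper we find the limit of the flow on such bundles when the base is Calabi--Yau or minimal of general type. We assume no sign of the bisectional curvature of the base and no symmetry of the initial metric.

Bundles over Calabi--Yau manifolds are the standard source of non-K\"ahler manifolds with trivial canonical bundle \cite{GP04}. On them the Aeppli class of the solution is constant and the canonical class gives no polarization, so there is no evident candidate for the limit. We show that the flow chooses a polarization by itself, and that this polarization may live on a different birational model of the base.

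Let $\pi\colon M\to Y$ be a holomorphic principal bundle over a connected projective manifold of dimension $m\geq1$, with structure group a complex torus $\mathsf T$. As in \cite{FSV26}, we assume that it is \emph{of type $(1,1)$}. This means that it has a connection $\theta$ with $d\theta$ of type $(1,1)$, where we view $\theta$ as a $(1,0)$-form with values in the space $\tf$ of holomorphic fundamental vector fields. The characteristic classes define an $\R$-linear map
$$
c\colon\tf^*\to N^1(Y)_\R\,,\qquad c(\xi):=[F_\xi]\,,\qquad F_\xi:=2\Im d(\xi\circ\theta)\,.
$$
Suppose that $c_1(Y)=0$ in $H^2(Y,\R)$. Let $\mu_Y$ be the Ricci-flat volume form of total mass one, and let $\mu$ be the $\mathsf T$-invariant probability measure on $M$ lying over it. Every big class $\alpha\in N^1(Y)_\R$ has an ample model $Y\dashrightarrow Y_\alpha$ \cite{BCHM10}, which carries a singular Ricci-flat metric \cite{EGZ09}. We regard this metric as a current $\omega_\alpha$ on $Y$ which charges no divisor. On a dense Zariski open set $Y^\circ$ it is a smooth K\"ahler metric with $\omega_\alpha^m=\vol(\alpha)\mu_Y$. The current $\omega_\alpha+[N_\alpha]$ represents $\alpha$, where $N_\alpha$ is the negative part of the divisorial Zariski decomposition \cite{Bou04}.

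\begin{thm}\label{CY}
Let $\pi\colon M\to Y$ be a holomorphic principal torus bundle of type $(1,1)$ over a projective manifold with $c_1(Y)=0$, and assume that the image of $c$ contains a big class. Let $g_0$ be any pluriclosed metric on $M$. Give $\tf^*$ the norm dual to $|V|^2=\int_Mg_0(V,\bar V)\,\mu$, and let $\alpha=c(\xi_*)$, where $\xi_*$ is the unique maximum point of
$$
\xi\mapsto\vol(c(\xi))\qquad\text{on the ball}\quad\{|\xi|^2\leq m\}\,.
$$
Then the pluriclosed flow starting at $g_0$ is immortal and
$$
\frac{\omega_t}{\sqrt t}\longrightarrow\pi^*\big(\omega_\alpha+[N_\alpha]\big)\qquad\text{as }t\to\infty\,,
$$
as currents on $M$ and strongly in $L^1_{\rm loc}(\pi^{-1}(Y^\circ))$.
\end{thm}

The maximum point is unique because $\vol^{1/m}$ is concave and homogeneous on the big cone. The limit depends on $g_0$ only through the norm on $\tf$. Hence, for elliptic bundles, it is independent of $g_0$ up to scale.

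When the base is of general type, the canonical class dominates and the scale of the solution changes.

\begin{thm}\label{GT}
Let $\pi\colon M\to Y$ be a holomorphic principal torus bundle of type $(1,1)$ over a projective manifold with $K_Y$ nef and big. Then every solution of the pluriclosed flow on $M$ is immortal, and $\omega_t/t\to\pi^*\omega_{\rm KE}$ as currents, where $\omega_{\rm KE}$ is the K\"ahler--Einstein current in $2\pi c_1(K_Y)$.
\end{thm}

Over a K3 surface, the pluriclosed condition nearly forces the bigness assumption of Theorem \ref{CY}.

\begin{cor}\label{K3}
Let $M$ be a holomorphic principal torus bundle of type $(1,1)$ over a projective K3 surface $Y$, with $c\neq0$. Assume that the image of $c$ is not spanned by the fibre class of an elliptic fibration. Then, along every solution of the pluriclosed flow, $\omega_t/\sqrt t$ converges to the pull-back of a Ricci-flat metric on a K3 orbifold, obtained from $Y$ by contracting a possibly empty set of $(-2)$-curves, plus a nonnegative combination of the divisors lying over these curves.
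\end{cor}

Contractions do occur. In Remark \ref{ex} we describe a family of simply connected threefolds in which the limit passes from a smooth K3 surface to a nodal one as the modulus of the fibre varies. We do not treat Calabi--Yau bases when the image of $c$ has no big class, and we prove no curvature or diameter estimates.

\medskip
Both theorems use the following result, which needs no fibration. We call $\int_M\tr_{g_0}g_t\;\mu$ the \emph{mass} of $\omega_t$.

\begin{thm}\label{general}
Let $M$ be a compact complex manifold with a volume form $\mu$ whose Ricci form $\rho=-\ii\ddb\log\mu$ is nonpositive. Then:
\begin{enumerate}
\item[$1.$] every solution of the pluriclosed flow on $M$ is immortal;

\vspace{0.1cm}
\item[$2.$] if two solutions $\omega_t,\omega_t'$ start in the same Aeppli class and the mass of $\omega_t$ is $O(\lambda(t))$ with $\lambda(t)\to\infty$, then $(\omega_t-\omega'_t)/\lambda(t)\to0$ as currents.
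\end{enumerate}
\end{thm}

The Schwarz lemma used in \cite{FSV26} does not suffice for part 1. We use instead that the area of holomorphic discs solves a heat equation on the space of discs. The idea of varying an extremal disc along a holomorphic frame that is unitary on the boundary is taken from recent work on rational curves and on Kobayashi's conjecture \cite{DGX26,LSWZ26,OAI26}. Part 2 comes from applying to the linearized flow a Bochner formula that Streets uses for potentials on K\"ahler manifolds \cite[Proposition 2.4]{Str26}. It reduces the two theorems to $\mathsf T$-invariant solutions. Such solutions are studied as a coupled flow on the base in \cite{GFGMS24}.

\medskip
The main work is the proof of Theorem \ref{CY}. Since the limit can be singular, we do not compare the flow with a model solution. We follow the vertical part of the potential and the logarithm of the volume form. After rescaling, these become constant in space, with values $\varphi(s)\in\tf^*$ and $\upsilon(s)\in\R$ which satisfy
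$$
\upsilon\leq\log\vol c(\varphi)\,,\qquad(\varphi',\xi)\geq m\big(e^{-\upsilon}\vol c(\xi)\big)^{1/m}\,,\qquad\upsilon'\geq\|\varphi'\|^2
$$
whenever $c(\xi)$ is big. This is a weak form of the gradient flow of $\log\vol$, in the spirit of Sandier and Serfaty \cite{SS04}. A finite-dimensional analogue of the expander entropy \cite{FIN05} then forces $\varphi(s)=\sqrt s\,\xi_*$.

\section{Proof of Theorem \ref{general}}\label{secgeneral}

Let $n=\dim_\C M$, $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$ and $\square=\partial_t-\Delta$. For a $(1,0)$-form $\beta$ we write
$$
D\beta:=2\Im\bar\partial\beta=\ii(\partial_{\bar j}\beta_i+\partial_i\overline{\beta_j})\,dz^i\wedge d\bar z^j\,,\qquad\dv\beta:=g^{i\bar j}\partial_{\bar j}\beta_i\,.
$$
With $T_{ij\bar k}=\partial_ig_{j\bar k}-\partial_jg_{i\bar k}$, we set
$$
\tau:=\tfrac12|T|^2,\quad\eta_i:=g^{p\bar q}T_{pi\bar q}\,,\quad u:=\log\frac{\omega^n}{\mu}\,,\quad b:=\eta+\tfrac12\partial u\,,\quad\vartheta:=\eta+\partial u\,.
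$$
Every pluriclosed metric satisfies
\begin{equation}\label{basic}
\dv\eta=\tau\,,\qquad|\eta|^2\leq n\tau\,,\qquad\int_M\dv\beta\;\mu=\int_M\langle\beta,\vartheta\rangle\,\mu\,.
\end{equation}
The first identity is the double trace of $\ddb\omega=0$, and the last is integration by parts. In this notation the flow reads (see \cite{ST10})
\begin{equation}\label{flow}
\partial_t\omega=Db-\rho\,,\qquad\text{so that}\qquad\square u=2\tau-\tr_g\rho\,.
\end{equation}
Since $2b=\vartheta+\eta$, the function $U(t):=\int_Mu\,\mu$ satisfies
\begin{equation}\label{energy}
U'=\int_M\big(|\vartheta|^2+\tau-\tr_g\rho\big)\mu\geq\frac1{C_n}\int_M\big(|\vartheta|^2+|b|^2+|\partial u|^2\big)\mu\,.
\end{equation}

\subsection{Long-time existence}
Let $g_t$ be a solution on $[0,t_*)$ with $t_*<\infty$. It extends past $t_*$ if $\tr_{g_t}g_0$ is bounded; see \cite{Str16}, \cite[Section 5]{GFJS23} and \cite[Section 2]{FSV26}. To prove this bound we consider holomorphic discs $f\colon\DD\to M$ and their areas
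$$
A_t(f):=\frac1{2\pi}\int_\DD f^*\omega_t=\frac1\pi\int_\DD|f'|^2_{g_t}\,.
$$
Norms of vectors refer to $g_0$ unless indicated. By \eqref{flow}, the area of a compact curve does not decrease. So there is $\sigma>0$ such that every rational curve has normalized area greater than $2\sigma$ at all times. An entire curve of finite area extends to $\mathbb P^1$. Hence Brody's lemma gives, for each $t_1<t_*$, a constant $R(t_1)$ such that
\begin{equation}\label{brody}
t\leq t_1\,,\quad A_t(f)\leq2\sigma\quad\Longrightarrow\quad|f'(0)|\leq R(t_1)\,.
\end{equation}

For $p>2$, the holomorphic discs of class $W^{1,p}$ form a complex Banach manifold. Its charts come from fibrewise biholomorphisms between neighbourhoods of graphs and open subsets of vector bundles \cite[Theorems 1.1 and 1.2]{For07}. The bundle $f^*T^{1,0}M$ has a holomorphic frame of class $W^{1,p}$. By factorizing its Gram matrix on $\partial\DD$ in the algebra of traces of $W^{1,p}$, we obtain such a frame $e_1,\dots,e_n$ which is $g_t$-unitary on $\partial\DD$; see \cite{CG81,LSWZ26}. For $k=1,2$, let $\cL_k$ denote the sum of the Levi forms at $f$ in the directions $\zeta^ke_1,\dots,\zeta^ke_n$. In a chart, the complex lines in these directions preserve the $(k-1)$-jet of $f$ at $0$.

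\begin{lem}\label{levi}
For each $t_1<t_*$ there are $p>2$ and $K>0$ with the following property. Put $\cE(f):=1+\int_\DD|f'|^p$. If $t\leq t_1$ and $f$ is a $W^{1,p}$ disc with $A_t(f)\leq2\sigma$, then at $f$
$$
\cL_kA_t=\partial_tA_t+kn\,,\qquad\cL_k\cE\leq K\cE\,.
$$
\end{lem}

\begin{proof}
Let $H$ be the Gram matrix of the frame with respect to $g_t$. For a holomorphic family $f_z$ with variation field $X$, the pluriclosed condition gives
$$
\partial_z\partial_{\bar z}|f_z'|_{g_t}^2=2\Re\partial_{\bar\zeta}\Big[T(X,f',\bar X)+\tfrac12\partial_\zeta|X|_{g_t}^2\Big]\,,
$$
whereas \eqref{flow} gives
$$
\partial_t|f'|_{g_t}^2=2\Re\partial_{\bar\zeta}\Big[\eta(f')+\tfrac12\partial_\zeta\log\det H\Big]\,.
$$
Sum the first bracket over $X=\zeta^ke_i$ and subtract the second. The result is
$$
\tfrac n2\partial_\zeta|\zeta|^{2k}+O\big((|H-I|+1-|\zeta|)(1+|f'|+|\nabla H|)\big)\,.
$$
Since $H-I\in W^{1,p}_0$, Hardy's inequality shows that the error divided by $1-|\zeta|$ is integrable. So the integral of the error over $\{|\zeta|=r\}$ tends to zero along a sequence $r\to1$, and Stokes' theorem gives the first formula.

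The Green potential of $|f'|^2$ is bounded at $0$ by \eqref{brody} and the area bound, hence everywhere by M\"obius invariance. For a constant vector $x\ne0$, the functions $\log(x^*H^{\pm1}x)$ have Laplacian at least $-C|f'|^2$. Therefore $C^{-1}\leq H\leq C$, with $C$ independent of $f$ and $p$.

The matrix $\Gamma=H^{-1}\partial_\zeta H$ satisfies $|\partial_{\bar\zeta}\Gamma|\leq C|f'|^2$. Write $\Gamma=\Gamma_0+\Gamma_1$, where $\Gamma_1$ is the Cauchy transform of $\partial_{\bar\zeta}\Gamma$ and $\Gamma_0$ is holomorphic. By the Hardy--Littlewood--Sobolev and H\"older inequalities,
$$
\|\Gamma_1\|_p\leq C_p\|f'\|_2\|f'\|_p\,.
$$
Let $\Pi$ be the Bergman projection. As $H=I$ on $\partial\DD$, we have $\Pi(H\Gamma)=\Pi(\partial_\zeta H)=0$, and so
$$
\Gamma_0=\Pi\big((I-\epsilon H)\Gamma_0\big)-\epsilon\,\Pi(H\Gamma_1)\,.
$$
For a fixed small $\epsilon$, the operator norm of $I-\epsilon H$ is uniformly less than $1$. The norm of $\Pi$ on $L^p$ tends to $1$ as $p\to2$. Thus, for $p$ close to $2$, we get $\|\Gamma\|_p\leq C\|f'\|_p$. Finally,
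\[
\cL_k\cE\leq C\int_\DD|f'|^{p-2}\big(1+|\Gamma|^2+|f'|^2\big)\leq K\cE\,.\qedhere
\]
\end{proof}

Lemma \ref{levi} yields a maximum principle, which we use three times. Consider the discs with a prescribed $(k-1)$-jet at $0$, and fix $\sigma'\leq2\sigma$. Let $B_t(f)$ be continuous for uniform convergence, smooth in $t$ and along holomorphic families, and less than $\sigma'$ whenever $A_t(f)\leq\sigma'$. Suppose that the implication
\begin{equation}\label{implication}
A_t(f)\leq\sigma'\quad\Longrightarrow\quad A_t(f)\geq B_t(f)
\end{equation}
holds at some initial time and fails at a later time $t_1$, for a disc that is smooth up to the boundary. Put $G:=A_t-B_t+\delta e^{2Kt}\cE$ with $\delta>0$ small. Between these two times, the pairs $(t,f)$ with $A_t(f)\leq\sigma'$ and $G\leq0$ form a nonempty set. This set is compact for uniform convergence, because on sublevel sets of $\cE$ the area is continuous and $\cE$ is lower semicontinuous. Choose a pair in it with least $t$. There $A_t(f)<B_t(f)<\sigma'$, $G=0$ and $\partial_tG\leq0$, and $f$ minimizes $G$ among the discs with $A_t<\sigma'$. By Lemma \ref{levi}, at this pair
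\begin{equation}\label{contact}
(\partial_t-\cL_k)B>-kn\,.
\end{equation}

\begin{lem}\label{holder}
There are $t_0<t_*$ and $C$ such that, if $t\in[t_0,t_*)$ and $f$ is a disc continuous up to the boundary with $A_t(f)\leq\sigma/2$, then
$$
\oint_{\partial\DD}d_{g_0}(f,f(0))\leq C\,A_t(f)^{1/2n}\,,
$$
where $\oint$ denotes the mean value.
\end{lem}

\begin{proof}
Choose $t_0$ with $2n(t_*-t_0)\leq\sigma/2$ and put $R=R(t_0)$. Take $k=2$, a $1$-jet with $|f'(0)|>R$, $\sigma'=2\sigma$ and $B=\sigma-2n(t-t_0)$. Then \eqref{implication} holds vacuously at $t_0$, and \eqref{contact} is impossible. Approximating an arbitrary disc by $f_r(\zeta)=f(r\zeta)$, we conclude that $A_t(f)\leq\sigma/2$ implies $|f'(0)|\leq R$, for all $t\in[t_0,t_*)$.

Next take $k=1$, $\sigma'=\sigma/2$ and $B=\kappa|f'(0)|^{2n}$. For small $\kappa>0$ we have $\kappa R^{2n}<\sigma'$. Moreover \eqref{implication} holds at $t_0$, by \eqref{brody} and the mean value inequality in a chart. Suppose that it fails later, and let $(t,f)$ be the pair chosen above. Write $f'=\sum x_ie_i$ with $x$ holomorphic, and put $v=f'(0)\ne0$. Since $\cE(f_r)\leq\cE(f)$, minimality gives
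$$
(1-r^{2n})B\geq A_t(f)-A_t(f_r)\geq(1-o(1))(1-r^2)|x(0)|^2\qquad\text{as }r\to1\,,
$$
so $|x(0)|^2\leq nB$. By the Cauchy--Schwarz inequality, $|v|^4\leq|x(0)|^2\sum|\langle e_i(0),v\rangle|^2$. Hence
$$
\cL_1B\geq\kappa n^2|v|^{2n-4}\sum_i|\langle e_i(0),v\rangle|^2\geq\frac{n^2B}{|x(0)|^2}\geq n\,,
$$
contradicting \eqref{contact}. So $\kappa|f'(0)|^{2n}\leq A_t(f)$ whenever $A_t(f)\leq\sigma/2$.

Apply this to the subdisc with centre $\zeta$ and radius $(1-|\zeta|)/2$, multiply by $(1-|\zeta|)^{-2}$ and integrate. We get
$$
\sup_{|\zeta|\le1/2}|f'|^{2n}+\int_\DD(1-|\zeta|)^{2n-2}|f'|^{2n}\leq CA_t(f)\,.
$$
The claim follows by integrating $|f'|$ along radii and using H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{general}-1$]
Fix an embedding $\Phi\colon M\to\R^N$ with $1$-Lipschitz components, and $\epsilon>0$. For $s\in[t_0,t_*)$, let $\Psi$ solve $\square\Psi=0$ on $[s,t_*)$ with $\Psi_s=\Phi$. We claim that $|\Psi^j-\Phi^j|\leq2\epsilon$ for all $j$, if $s$ is close to $t_*$.

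Fix $x\in M$ and put $w=\pm(\Psi^j-\Phi^j(x))$. On discs centred at $x$, take $k=1$, $\sigma'=\sigma/2$ and
$$
B_t(f)=\lambda\Big(\oint_{\partial\DD}w_t\circ f-\epsilon\Big)-n(t-s)\,.
$$
We have $B\le\lambda\operatorname{diam}(M,g_0)$. If $A_s(f)\leq\sigma'$ and $B_s(f)>0$, then $A_s(f)\geq(\epsilon/C)^{2n}$ by Lemma \ref{holder}. So \eqref{implication} holds at time $s$ for a small $\lambda>0$ that is independent of $s$ and $x$. The frame $\zeta e_i$ is unitary on $\partial\DD$, so $(\partial_t-\cL_1)B=-n$, and \eqref{implication} persists. For the constant disc it says that $w_t(x)\leq\epsilon+n(t-s)/\lambda$, which proves the claim.

Put $\Lambda=\tr_{g_t}g_0$. We have $|\Delta\Phi|\leq C\Lambda$ and $|\partial\Phi|^2_{g_t}\geq\Lambda/C$. So, for small $\epsilon$, the bounded function $\psi=|\Phi-\Psi|^2+|\Psi|^2$ satisfies
$$
\square\psi=-2(\Phi-\Psi)\cdot\Delta\Phi-2|\partial(\Phi-\Psi)|_{g_t}^2-2|\partial\Psi|_{g_t}^2\leq-\frac{\Lambda}{2C}\,.
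$$
The Schwarz lemma \cite[Lemma 6.2]{Str16} gives $\square\log\Lambda\leq C'\Lambda$. The maximum principle for $\log\Lambda+2CC'\psi$ now bounds $\Lambda$.
\end{proof}

\subsection{Comparison of solutions}
\begin{proof}[Proof of Theorem $\ref{general}-2$]
Write $\omega_0'=\omega_0+D\gamma$. For $s\in[0,1]$, let $\omega^s_t$ be the solution starting at $\omega_0+sD\gamma$. Let $\nabla$ be the Chern connection. In a unitary frame, the variation of $b$ in a direction $h$ is $\nabla_ph_{i\bar p}-\frac12\partial_i\tr h$. For $h=D\beta$ this equals
$$
\nabla_p\nabla_{\bar p}\beta_i-T_{pi\bar k}\overline{\nabla_{\bar k}\beta_p}-\ii\partial_i\Im\dv\beta\,,
$$
and the last term is annihilated by $D$. So let $\beta=\beta^s_t$ solve the linear parabolic system
$$
\partial_t\beta_i=\nabla_p\nabla_{\bar p}\beta_i-T_{pi\bar k}\overline{\nabla_{\bar k}\beta_p}\,,\qquad\beta^s_0=\gamma\,,
$$
along $\omega^s_t$. The linearized flow is strictly parabolic on $\ddb$-closed variations, so uniqueness gives $\partial_s\omega^s_t=D\beta^s_t$. The flow is also $\partial_tg_{i\bar j}=-{\rm Ric}^{(2)}_{i\bar j}+T_{pi\bar k}\overline{T_{pj\bar k}}$ \cite{ST10}. Hence the curvature terms in the Bochner formula cancel, and
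$$
\square|\beta|^2=-|\nabla^{1,0}\beta|^2-\sum_{p,k}\big|\nabla_{\bar k}\beta_p+T_{pi\bar k}\overline{\beta_i}\big|^2\leq0\,.
$$
It follows that
\begin{equation}\label{contraction}
|\beta^s_t|_{g^s_t}\leq C\qquad\text{for all }s\text{ and }t\,.
\end{equation}
If $\mathcal M^s$ is the mass of $\omega^s_t$, then $|\partial_s\mathcal M^s|\leq C\int_M|\beta^s_t|_{g_0}\,\mu\leq C\sqrt{\mathcal M^s}$. Thus $\mathcal M^s=O(\lambda)$ uniformly in $s$. So $\omega'_t-\omega_t=D\int_0^1\beta^s_t\,ds$, where the integral has $L^1$ norm $O(\sqrt\lambda)$.
\end{proof}

\section{Proof of Theorem \ref{CY}}\label{secCY}

The first two subsections apply to both Theorem \ref{CY} and Theorem \ref{GT}. In the second case $K_Y$ is semiample, and we let $\mu_Y$ be a probability volume form with $\rho\leq0$. The Ricci form of $\mu$ is the pull-back of that of $\mu_Y$, so Theorem \ref{general} applies and all solutions are immortal. We fix a K\"ahler form $\omega_Y$ in an ample class, and we omit $\pi^*$.

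\subsection{Invariant solutions}\label{secinv}
The Hermitian product $\int_Mg(V,\bar W)\,\mu$ on $\tf$ depends only on the Aeppli class of $g$, because $\mu$ is invariant. Let $V_a$ be a unitary basis, and let $\bar\omega_0$ be the average of $\omega_0$ over $\mathsf T$. Convolving $\omega_0$ with the Green function of $\mathsf T$, we find a $\ddb$-closed form $\gamma$ such that $\omega_0-\bar\omega_0=\sum L_{V_a}L_{\bar V_a}\gamma$. By Cartan's formula, $L_VL_{\bar V}\gamma$ equals $\pm\iota_V\iota_{\bar V}\ddb\gamma=0$ modulo the images of $\partial$ and $\bar\partial$. So $\omega_0$ and $\bar\omega_0$ have the same Aeppli class.

Until the last step of this section we assume that $\omega_0$, and hence $\omega_t$, is invariant. Then $g_t(V_a,\bar V_b)$ is pluriharmonic, so it equals $\delta_{ab}$. The forms $\theta^a=g_0(\cdot,\bar V_a)$ define a connection and are $\ddb$-closed. The $(2,0)$-part of its curvature is therefore a $\partial$-exact holomorphic form on $Y$, and so it vanishes. We use this connection to define $F_\xi$, and we denote its horizontal distribution by $\cH$. On $\tf^*$ we use the real inner product and norm
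$$
(\xi,\xi'):=2\Re\sum_a\xi_a\overline{\xi'_a}\,,\qquad\|\xi\|^2=2|\xi|^2\,.
$$

Write $\int_0^tb\,dt=\sum\phi_a\theta^a+\gamma_t$, where $\phi\colon Y\to\tf^*$ and $\gamma_t$ is a $(1,0)$-form on $Y$. Let $\omega_\cH$ be the restriction of $\omega_t$ to $\cH$, viewed as a metric on $Y$. By \eqref{flow},
\begin{equation}\label{horizontal}
\omega_\cH=\omega_\cH(0)-t\rho+F_\phi+D\gamma_t\,,\qquad g_t(V_a,\bar{\,\cdot\,})=\bar\theta^a+\bar\partial\phi_a\,,
\end{equation}
where $F_\phi$ is evaluated pointwise. By invariance, $\partial_t\phi_a=b(V_a)=\eta(V_a)$. In coordinates in which the $V_a$ are coordinate fields, this equals $g^{p\bar q}\partial_pg_{a\bar q}=\Delta\phi_a+\overline{\dv\theta^a}$. Hence
\begin{equation}\label{phi}
\square(\phi,\xi)=\tr_gF_\xi\,,\qquad\|\partial_t\phi\|^2\leq2|b|^2\,,\qquad|\bar\partial\phi_a|^2_{\omega_Y}\leq\tr_{\omega_Y}\omega_\cH\,.
\end{equation}
The last inequality is Cauchy--Schwarz applied to \eqref{horizontal}. It shows that, if the mass of $\omega_\cH$ is $O(\lambda)$ with $\lambda\to\infty$, then $(\omega_t-\omega_\cH)/\lambda\to0$ in $L^1$.

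Let $\check\omega\leq\omega_\cH$ be the quotient metric on $Y$. We add a constant to $u$ so that $e^u=\check\omega^m/\mu_Y$. Then every positive $(1,1)$-form $\Theta$ on $Y$ satisfies
\begin{equation}\label{amgm}
\tr_g\Theta=\tr_{\check\omega}\Theta\geq m\,(\Theta^m/\mu_Y)^{1/m}e^{-u/m}\,.
\end{equation}
Put $y(t):=1+\|\phi\|_{L^2(\mu_Y)}$. Integrate \eqref{horizontal} against $\omega_Y^{m-1}$ and use Jensen's inequality, and combine \eqref{phi} with \eqref{energy}. With $z=y$ in Theorem \ref{CY} and $z=y+t$ in Theorem \ref{GT}, we obtain
\begin{gather}
\int_Y\tr_{\omega_Y}\omega_\cH\;\mu_Y\leq Cz\,,\qquad U\leq m\log z+C\,,\label{upper}\\
y(t)-y(t')\leq C\sqrt{t-t'}\,\big(U(t)-U(t')\big)^{1/2}\qquad(t'<t)\,.\label{speed}
\end{gather}

\subsection{The limit currents}\label{seccurrents}
Suppose that $c_1(Y)=0$ and that $\alpha\in N^1(Y)_\R$ is big. A small multiple of $\alpha$ is the class of a klt adjoint divisor. By \cite[Theorem 1.2]{BCHM10}, there is a smooth projective modification $p\colon\widehat Y\to Y$ such that $p^*\alpha=P+[E]$. Here $P$ is the pull-back of an ample class on $Y_\alpha$, and $E\geq0$ is exceptional over $Y_\alpha$. In particular $N_\alpha=p_*E$ and
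\begin{equation}\label{orth}
p^*\alpha\cdot P^{m-1}=P^m=\vol(\alpha)\,.
\end{equation}
By \cite{EGZ09} and \cite[Theorem 5.1]{BEGZ10}, the class $P$ contains a positive current with bounded potentials and Monge--Amp\`ere measure $\vol(\alpha)p^*\mu_Y$, which is a smooth K\"ahler metric on a Zariski open set. Its push-forward is $\omega_\alpha$.

In the case of Theorem \ref{GT} we consider only $\alpha=[-\rho]$, with $p={\rm id}$ and $E=0$. Then $\omega_\alpha=\omega_{\rm KE}=-\rho+\ii\ddb\psi_0$, where $\psi_0$ is bounded, smooth on a Zariski open set, and $\omega_{\rm KE}^m=e^{\psi_0}\mu_Y$ \cite{Tsu88,EGZ09}.

In both cases, write $\alpha$ as the sum of an ample class and an effective divisor. We take the support of the divisor so large that, on its complement $Y^\circ$, the map $p$ is an isomorphism, $N_\alpha$ vanishes and $\omega_\alpha$ is a smooth K\"ahler metric. This gives a K\"ahler current $S_1\in\alpha$ which is smooth on $Y^\circ$. As in \cite{Tsu88}, put
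\begin{equation}\label{tsuji}
\Theta_\epsilon:=(1-\epsilon)(\omega_\alpha+[N_\alpha])+\epsilon S_1\in\alpha\,,\qquad0<\epsilon<1\,.
\end{equation}
The potential of $\Theta_\epsilon$ is smooth on $Y^\circ$ and tends to $-\infty$ along $Y\setminus Y^\circ$, and $\Theta_\epsilon\geq(1-\epsilon)\omega_\alpha$.

The next lemma characterizes $\omega_\alpha+[N_\alpha]$ among currents that need not be closed. Let $\nu$ be the invariant probability measure on $M$ lying over $\omega_\alpha^m/\vol(\alpha)$. It is comparable to $\mu$, and equal to $\mu$ when $c_1(Y)=0$.

\begin{lem}\label{rigid}
Let $\omega_j$ be Hermitian metrics on $\pi^*TY$ whose fibrewise averages converge weakly to a $\ddb$-closed current $S$ in the Aeppli class of $\alpha$. Put $I_j=\int_M\log(\omega_j^m/\omega_\alpha^m)\,\nu$. Then $\limsup I_j\leq0$. If $\liminf I_j\geq0$, then $S=\omega_\alpha+[N_\alpha]$ and $\omega_j\to\omega_\alpha$ in $L^1_{\rm loc}(\pi^{-1}(Y^\circ))$.
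\end{lem}

\begin{proof}
On $\widehat Y$ write $\omega_\alpha=\omega_P+\ii\ddb\hat\psi$, with $\omega_P\geq0$ smooth and $\hat\psi$ bounded. Let $\hat\omega$ be a K\"ahler form. Let $\chi$ be strictly $\hat\omega$-plurisubharmonic, smooth on $Y^\circ$, and tending to $-\infty$ along its complement. With a regularized maximum and a large constant $C$, the forms
$$
\omega_P+\epsilon\hat\omega+\ii\ddb\max\{\hat\psi+\epsilon\chi,-C\}
$$
are K\"ahler on $\widehat Y$. As $\epsilon\to0$ they converge to $\omega_\alpha$ locally uniformly on $Y^\circ$. By \cite[Theorem 3]{AB95}, $S$ is the push-forward of a positive $\ddb$-closed current in the Aeppli class of $p^*\alpha$. Pair this current with the $(m-1)$-st powers of the forms above. Fatou's lemma and \eqref{orth} give
$$
\int_{Y^\circ}S\wedge\omega_\alpha^{m-1}\leq\vol(\alpha)\,.
$$

Put $Q_j=\omega_\alpha^{-1}\omega_j$ and $q_j=\tr Q_j-m-\log\det Q_j\geq0$. Let $f\in C_c^\infty(Y^\circ)$ with $0\leq f\leq1$. The last inequality gives $\limsup\int f\tr Q_j\;\nu\leq m$. Also $\log\det Q_j\leq C(1+\tr_{\omega_Y}\omega_j)^{1/2}$, and the masses of the $\omega_j$ are bounded. Therefore
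$$
\limsup_j\Big(I_j+\int_Mfq_j\,\nu\Big)\leq C\Big(\int_M(1-f)\,\nu\Big)^{1/2}\,.
$$
Letting $f$ increase to $1$ proves the first claim. If $\liminf I_j\geq0$, it also shows that $q_j\to0$ in $L^1_{\rm loc}$. Since $|Q_j-I|\leq C(q_j+\sqrt{q_j})$, we get $Q_j\to I$ in $L^1_{\rm loc}$.

In this case $S-\omega_\alpha$ is a positive $\ddb$-closed current supported on $Y\setminus Y^\circ$. By the support theorem of \cite{Bas94}, it is an effective divisor $N$. So $S$ is a closed positive current in $\alpha$, and $N\geq N_\alpha$ by \cite{Bou04}. The two divisors are cohomologous, hence equal.
\end{proof}

\subsection{The rescaled limit}
From now on $c_1(Y)=0$, so $\rho=0$ and $\square u=2\tau\geq0$. We write $\vol(\xi)$ for $\vol(c(\xi))$, and we call $\xi$ big if $c(\xi)$ is big.

Let $\xi$ be big. Write the current \eqref{tsuji} in the class $c(\xi)$ as $F_\xi+\ii\ddb\psi$ with $\psi\leq0$, and put
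$$
w:=(\phi,\xi)-\psi\,,\qquad\kappa:=m(1-\epsilon)\vol(\xi)^{1/m}\,.
$$
By \eqref{phi} and \eqref{amgm}, $\square w\geq\kappa e^{-u/m}$ over $Y^\circ$. Since $\square e^{-u/m}\leq0$, for every $t'\geq0$ we have
\begin{equation}\label{super}
\square\big(w-\kappa(t-t')e^{-u/m}\big)\geq0\qquad(t\geq t')\,.
\end{equation}
The function $w$ is nonnegative at $t=0$ and tends to $+\infty$ along $Y\setminus Y^\circ$. The minimum principle gives
\begin{equation}\label{lower}
w\geq\kappa\,t\,e^{-u/m}\,.
\end{equation}

\begin{lem}\label{apriori}
For $t\geq1$ we have $y(t)\leq C\sqrt t$ and $|U(t)-\frac m2\log t|\leq C$.
\end{lem}

\begin{proof}
By \eqref{lower} and Jensen's inequality, $U\geq m\log(t/y)-C$. Put $x(t)=\max\{1,y(t)/\sqrt t\}$. Together with \eqref{upper} this gives $U(t)-U(t/4)\leq m\log(x(t)x(t/4))+C$. By \eqref{speed},
$$
x(t)\leq\tfrac12x(t/4)+C\big(1+\log x(t)+\log x(t/4)\big)^{1/2}\,.
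$$
Taking the supremum over $[1,t]$ shows that $x$ is bounded, and both claims follow.
\end{proof}

Take any sequence $\lambda_j\to\infty$, and for $s>0$ put
$$
\phi_j(s):=\frac{\phi(\lambda_js)}{\sqrt{\lambda_j}}\,,\qquad u_j(s):=u(\lambda_js)-\frac m2\log\lambda_j\,.
$$
Let $J\subset(0,\infty)$ be a compact interval. By \eqref{energy}, \eqref{phi}, \eqref{upper} and Lemma \ref{apriori}, $\partial_s\phi_j$ is bounded in $L^2(Y\times J)$, and $\|\bar\partial\phi_j(s)\|_{L^2}^2\leq C\lambda_j^{-1/2}$ for $s\in J$. Since $|\partial u|^2_{\omega_Y}\leq|\partial u|^2_g\tr_{\omega_Y}\omega_\cH$, we also have
$$
\int_J\|du_j(s)\|^2_{L^1(\omega_Y)}\,ds\leq C\lambda_j^{-1/2}\,.
$$
Apply the Poincar\'e inequality on $Y$, and Helly's theorem to the nondecreasing functions $\int u_j\,\mu_Y$. After passing to a subsequence, we find $\varphi\in W^{1,2}_{\rm loc}((0,\infty),\tf^*)$ and a nondecreasing function $\upsilon\colon(0,\infty)\to\R$ such that:
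\begin{itemize}
\item $\phi_j(s)\to\varphi(s)$ in $L^2(Y)$ and $\int_Yu_j(s)\,\mu_Y\to\upsilon(s)$, for every $s$;
\item $\partial_s\phi_j\to\varphi'$ weakly in $L^2(Y\times J)$, for every $J$;
\item $u_j(s)\to\upsilon(s)$ in $L^1(Y)$, for $s$ in a set $\Sigma$ of full measure.
\end{itemize}
By Lemma \ref{apriori}, for all $s>0$,
\begin{equation}\label{limitbounds}
\|\varphi(s)\|\leq C\sqrt s\,,\qquad|\upsilon(s)-\tfrac m2\log s|\leq C\,.
\end{equation}

\begin{prop}\label{three}
Each $\varphi(s)$ is big, and
\begin{align}
\upsilon&\leq\log\vol(\varphi)&&\text{for every }s\,,\label{I}\\
(\varphi',\xi)&\geq m\big(e^{-\upsilon}\vol(\xi)\big)^{1/m}&&\text{for almost every $s$ and all big }\xi\,,\label{II}\\
\upsilon'&\geq\|\varphi'\|^2&&\text{for almost every }s\,.\label{III}
\end{align}
\end{prop}

\begin{proof}
We begin with \eqref{I}. By \eqref{horizontal} and \eqref{upper}, the metrics $\omega_\cH(\lambda_js)/\sqrt{\lambda_j}$ subconverge to a $\ddb$-closed current in the Aeppli class of $c(\varphi(s))$. Their volume forms are at least $e^{u_j(s)}\mu_Y$. Add $r\omega_Y$ to them, where $r\geq0$ is such that $c(\varphi(s))+r[\omega_Y]$ is big. Lemma \ref{rigid} gives $\upsilon(s)\leq\log\vol(c(\varphi(s))+r[\omega_Y])$. The volume is continuous and vanishes outside the big cone. So $\varphi(s)$ is big and \eqref{I} holds.

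\smallskip
For \eqref{II}, fix $s_0<s_1$ in $\Sigma$, and put
$$
w_j:=\frac{w(\lambda_js)}{\sqrt{\lambda_j}}\,,\qquad W_j:=w_j-\kappa(s-s_0)e^{-u_j/m}\,,\qquad v_j:=u_j+w_j+C_0\,.
$$
By \eqref{super}, $W_j$ and $v_j$ are supersolutions of the heat equation for $s\in[s_0,s_1]$. By \eqref{lower}, $w_j\geq\kappa se^{-u_j/m}$. Hence $W_j\geq0$, and $v_j\geq|u_j|$ for a suitable constant $C_0$. At $s_0$, the functions $W_j$ converge in measure to $a:=(\varphi(s_0),\xi)>0$. We must show that their limit at $s_1$ is at least $a$. This is not automatic, because the heat kernel could concentrate on sets of small $\mu$-measure.

Fix $R>0$ and put
$$
Z:=\Big(a-W_j-\frac aRv_j\Big)_+\,,\qquad G:=Z^ke^{\chi(u_j)}\,,\qquad\chi(x):=(n+2)e^{R-x}\,,
$$
where $k\geq\max\{4,2\chi(-R)^2\}$. We have $0\le Z\leq a$, and $Z$ has compact support in $Y^\circ$. Where $Z>0$, we have $\square Z\leq0$ and $|u_j|\leq R$, so that $-\chi'=\chi''\geq n+2$. There, in the original time variable,
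\begin{align*}
\square\log G&\leq k|\partial\log Z|^2+2\tau\chi'-\chi''|\partial u|^2\\
&\leq\tfrac2k|\partial\log G|^2+\tfrac2k\chi'^2|\partial u|^2+2\tau\chi'-\chi''|\partial u|^2\\
&\leq\tfrac12|\partial\log G|^2-n\tau-|\partial u|^2\leq\tfrac12|\partial\log G|^2-\tfrac12|\vartheta|^2\,.
\end{align*}
By \eqref{basic},
$$
\frac d{dt}\int_MG\,\mu=\int_MG\big(\square\log G-|\partial\log G|^2+\Re\langle\partial\log G,\vartheta\rangle\big)\mu\leq0\,.
$$
Thus $\int Z(s_1)^k\mu\leq C_R\int Z(s_0)^k\mu\to0$ as $j\to\infty$. At $s_1$, both $W_j$ and $v_j$ converge in measure to constants that do not depend on $R$. Letting $R\to\infty$, we obtain
$$
(\varphi(s_1)-\varphi(s_0),\xi)\geq\kappa(s_1-s_0)e^{-\upsilon(s_1)/m}\,.
$$
Let $\epsilon\to0$ and then $s_0\to s_1$. This proves \eqref{II} at every point of $\Sigma$ where $\varphi$ is differentiable.

\smallskip
For \eqref{III} we need a version of \eqref{energy} with the sharp constant. Put $\delta=1/(3n)$, and for $\epsilon>0$ define
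$$
q(x):=\epsilon e^{\delta x}\,,\qquad\ell:=\frac q{1+q}\,,\qquad\Psi(x):=\int_{-\infty}^x\exp\Big(\frac r2-\frac{q(r)}{2\delta}\Big)dr\,.
$$
The functions $\Psi$ and $\Psi'$ are bounded, $\Psi''=\frac12(1-q)\Psi'$, and $0\leq\ell'\leq\delta\ell$. We evaluate all of them at $u_j$. Then
$$
\Psi'\vartheta-\Psi''\partial u=\Psi'(1+q)(b-\ell\eta)\,.
$$
Since $\partial_tu=2\Re\dv b$, the identities \eqref{basic} give
\begin{align*}
\frac12\frac d{dt}\int_M\Psi\,\mu&=\Re\int_M\Psi'(1+q)\langle b,b-\ell\eta\rangle\,\mu\,,\\
\int_M\Psi'\ell\tau\,\mu&=\Re\int_M\Psi'\big((1+q)\langle\ell\eta,b-\ell\eta\rangle-\ell'\langle\eta,\partial u\rangle\big)\mu\,.
\end{align*}
Subtracting, we find
$$
\frac12\frac d{dt}\int_M\Psi\,\mu=\int_M\Psi'\big((1+q)|b-\ell\eta|^2+\ell\tau+\ell'\Re\langle\eta,\partial u\rangle\big)\mu\,.
$$
From $\partial u=2(b-\ell\eta)-2(1-\ell)\eta$ we get $|\langle\eta,\partial u\rangle|\leq|b-\ell\eta|^2+3n\tau$. So the bracket is at least $|b-\ell\eta|^2$. As $(b-\ell\eta)(V_a)=(1-\ell)\partial_t\phi_a$, this yields
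$$
\frac d{ds}\int_Y\Psi(u_j)\,\mu_Y\geq\int_Y\Psi'(u_j)(1-\ell(u_j))^2\|\partial_s\phi_j\|^2\mu_Y\,.
$$
The coefficient on the right is bounded and converges in measure on $Y\times[s_0,s_1]$. By weak lower semicontinuity, for $s_0<s_1$ in $\Sigma$,
$$
\Psi(\upsilon(s_1))-\Psi(\upsilon(s_0))\geq\int_{s_0}^{s_1}\Psi'(\upsilon)(1-\ell(\upsilon))^2\|\varphi'\|^2\,ds\,.
$$
Hence $\upsilon'\geq(1-\ell(\upsilon))^2\|\varphi'\|^2$ almost everywhere. Letting $\epsilon\to0$ along a sequence gives \eqref{III}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{CY}$]
By homogeneity, $\|\xi_*\|^2=2m$, and $\xi_*$ is the only maximum point of $\log\vol(\xi)-\frac14\|\xi\|^2$ on $\tf^*$. The maximum is $\mathcal W_*=\log\vol(\xi_*)-\frac m2$. Consider
$$
\mathcal W(s):=\upsilon(s)-\frac m2\log s-\frac{\|\varphi(s)\|^2}{4s}\,.
$$
By \eqref{I}, $\mathcal W\leq\mathcal W_*$, and equality forces $\varphi(s)=\sqrt s\,\xi_*$. By \eqref{I} and \eqref{II} with $\xi=\varphi(s)$, we have $(\varphi',\varphi)\geq m$. Then \eqref{III} gives, almost everywhere,
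\begin{equation}\label{entropy}
s\,\mathcal W'\geq\Big\|\sqrt s\,\varphi'-\frac\varphi{2\sqrt s}\Big\|^2+\frac{(\varphi',\varphi)-m}2\geq0\,.
\end{equation}
The singular part of $d\upsilon$ is nonnegative, so $\mathcal W$ is nondecreasing. It is bounded by \eqref{limitbounds}. Hence the two nonnegative terms in \eqref{entropy} tend to zero along a sequence $s_k\to0$ at which \eqref{II} holds. Along it, $\|\varphi\|^2/s\to2m$ and $s\|\varphi'\|^2\to m/2$. By the Cauchy--Schwarz inequality, $\limsup\sqrt{s_k}\,(\varphi'(s_k),\xi_*)\leq m$. So \eqref{II} with $\xi=\xi_*$ gives
$$
\liminf_k\big(\upsilon(s_k)-\tfrac m2\log s_k\big)\geq\log\vol(\xi_*)\,.
$$
Thus $\lim_{s\to0}\mathcal W\geq\mathcal W_*$, and $\mathcal W\equiv\mathcal W_*$. The sequence $\lambda_j$ was arbitrary, so, with $\alpha=c(\xi_*)$,
\begin{equation}\label{limits}
\phi/\sqrt t\to\xi_*\ \text{ in }L^2(Y)\,,\qquad U(t)-\tfrac m2\log t\to\log\vol(\alpha)\,.
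\end{equation}
By \eqref{horizontal} and Lemma \ref{rigid}, every weak limit of $\omega_\cH/\sqrt t$ equals $\omega_\alpha+[N_\alpha]$. This proves convergence as currents for invariant solutions.

Now let $\omega_0$ be arbitrary. Its average is Aeppli cohomologous to it, so convergence as currents follows from Theorem \ref{general}. For the strong convergence, let $\omega^s_t$ be the family used in the proof of that theorem, with $\omega^0_t$ invariant and $\omega^1_t=\omega_t$. By \eqref{basic}, \eqref{energy} and \eqref{contraction},
$$
|\partial_sU^s|=2\Big|\Re\int_M\langle\beta^s,\vartheta^s\rangle\,\mu\Big|\leq C(\partial_tU^s)^{1/2}\,.
$$
The masses are $O(\sqrt t)$, so $U^s=O(\log t)$. Hence the mean of $|\partial_sU^s|$ over $[t-\sqrt t,t]$ tends to zero uniformly in $s$. Each $U^s$ is nondecreasing, so \eqref{limits} gives
$$
U^1(t)\geq U^0(t-\sqrt t)-o(1)=\tfrac m2\log t+\log\vol(\alpha)-o(1)\,.
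$$
Let $\cH$ be the horizontal distribution of $\omega^0_0$. Fischer's determinant inequality gives $e^u\leq\det\big(g_t(V_a,\bar V_b)\big)\,(\omega_t|_\cH)^m/\mu_Y$. The matrix $g_t(V_a,\bar V_b)$ has mean $I$, so the mean of its log-determinant is nonpositive. Therefore the metrics $\omega_t|_\cH/\sqrt t$ satisfy the hypotheses of the equality case of Lemma \ref{rigid}, and they converge to $\omega_\alpha$ in $L^1_{\rm loc}(\pi^{-1}(Y^\circ))$. The vertical and mixed components of $\omega_t/\sqrt t$ are $O(t^{-1/2})$ and $O(t^{-1/4})$ in $L^1$, respectively. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{GT}}

\begin{proof}[Proof of Theorem $\ref{GT}$]
By Theorem \ref{general} and Subsection \ref{secinv}, we may assume that the solution is invariant. Write the current $S_1$ of Subsection \ref{seccurrents} as $-\rho+\ii\ddb\psi_1$ with $\psi_1\leq\psi_0$, and put $\psi=(1-\epsilon)\psi_0+\epsilon\psi_1$. Then $\Theta_\epsilon^m\geq(1-\epsilon)^me^\psi\mu_Y$ on $Y^\circ$. By \eqref{flow} and \eqref{amgm},
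$$
\square(u-\psi)\geq\tr_g\Theta_\epsilon\geq m(1-\epsilon)e^{-(u-\psi)/m}\,.
$$
The minimum principle gives $e^{(u-\psi)/m}\geq(1-\epsilon)t$. Letting $\epsilon\to0$, we obtain
\begin{equation}\label{KElower}
(\omega_\cH/t)^m\geq\omega_{\rm KE}^m\qquad\text{on }Y^\circ\,.
\end{equation}
By \eqref{upper} and \eqref{speed}, $y(t)=O(\sqrt{t\log t})$. So $\omega_\cH/t$ has bounded mass, and by \eqref{horizontal} each of its weak limits is $\ddb$-closed and lies in the Aeppli class of $-\rho$. By \eqref{KElower} and Lemma \ref{rigid}, each such limit is $\omega_{\rm KE}$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{K3}$]
An invariant pluriclosed metric has the form $\check\omega+\ii\sum\theta^a\wedge\bar\theta^a$, so $\ii\ddb\check\omega=\sum d\theta^a\wedge d\bar\theta^a$. Integrating over $Y$ shows that the quadratic form $c(\xi)^2$ on $\tf^*$ has trace zero.

Suppose that no $c(\xi)$ is big. A class of positive square is big up to sign, so the quadratic form is nonpositive, hence zero. By the Hodge index theorem, the image of $c$ is spanned by an integral class $L$ with $L^2=0$. By Riemann--Roch we may take $L$ effective. In the Zariski decomposition $L=P+N$ we have $P^2=0$, so $N^2=0$ and $N=0$. Thus $L$ is nef, and it is a multiple of the fibre class of an elliptic fibration. This case was excluded, so Theorem \ref{CY} applies. The ample model of a big class on a K3 surface is obtained by contracting the $(-2)$-curves orthogonal to its positive part, and these include the components of its negative part.
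\end{proof}

\begin{rmk}\label{ex}
Let $Y$ be an elliptic K3 surface whose Picard group is generated by the fibre class $f$ and a section $C$. Put $f'=f+C$, so that $f^2=f'^2=0$ and $f\cdot f'=1$. For $\ell>0$, let $M_\ell$ be the principal bundle with fibre $\C/(\Z+\ii\ell\,\Z)$ and $[d\theta]=f+\ii\ell f'$. These threefolds are mutually diffeomorphic and simply connected, and they have trivial canonical bundle. Since $\int_Yd\theta\wedge d\bar\theta=0$, there is a function $h>0$ such that $h\,\omega_Y+\ii\theta\wedge\bar\theta$ is pluriclosed.

The classes in the image of $c$ are the multiples of $xf+\ell yf'$ with $x^2+y^2=1$. Such a class has volume $2\ell xy$ if $x\geq\ell y\geq0$, where it is nef, and volume $\frac12(x+\ell y)^2$ if $|x|\leq\ell y$. Otherwise its volume is zero. So, up to a positive factor,
$$
\alpha=f+\ell f'\quad\text{if }\ell<1\,,\qquad\alpha=f+\ell^2f'\quad\text{if }\ell\geq1\,.
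$$
For $\ell<1$, every rescaled solution converges to a smooth Ricci-flat metric on $Y$. For $\ell\geq1$, the limit metric lives on the nodal surface obtained by contracting $C$. For $\ell>1$, moreover, $N_\alpha$ is a positive multiple of $C$, so a definite fraction of the mass of $\omega_t$ concentrates on the Hopf surface $\pi^{-1}(C)$.
\end{rmk}

\end{document}
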